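\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\title{A short proof of the topological 4-genus bounds for torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\lk}{lk}

\begin{document}
\begin{abstract}
Baader, Feller, Lewark and Liechti showed, with the help of a computer, that
the topological slice genus of a torus knot with non-maximal signature is at
most six sevenths of its genus, and asymptotically less than three quarters.
We give a short proof of both results by hand. It also shows that the
asymptotic ratio is exactly one half.
\end{abstract}
\maketitle

\section{Introduction}

By the work of Kronheimer and Mrowka~\cite{KM}, a torus knot bounds no smooth
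surface in the $4$-ball of genus less than its Seifert genus
$g(T(p,q))=\frac12(p-1)(q-1)$. Locally flat surfaces can do better, as
Rudolph~\cite{Ru} deduced from Freedman's disc theorem. Baader, Feller, Lewark
and Liechti~\cite{BFLL} measured this effect by the genus defect
$\Delta g=g-g_4$, where $g_4$ denotes the topological slice genus. The
signature forces the defect to vanish for $T(2,n)$, $T(3,4)$ and $T(3,5)$. For
all other torus knots they obtained the following estimate, which is an
equality for $T(3,8)$.

\begin{theorem}[{\cite[Theorem~1]{BFLL}}]\label{T1}
Every torus knot $K$ other than $T(2,n)$, $T(3,4)$ and $T(3,5)$ satisfies
\[ g_4(K)\le \frac67\, g(K). \]
\end{theorem}

They also proved that $g_4/g$ tends to a limit smaller than $\frac34$ as both
parameters grow \cite[Theorem~2]{BFLL}. Their proofs depend on a computer
search in Seifert forms and, for Theorem~\ref{T1}, on a table of eighty torus
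links. Using null-homologous twists, McCoy~\cite{Mc} lowered the asymptotic
bound to $\frac23$. Baader, Banfield and Lewark~\cite{BBL} determined $g_4$ for
torus knots on three strands, lowered the bound to $\frac{14}{27}$, and
predicted that the limit is $\frac12$. The purpose of this note is to give a
short common proof of the two theorems of~\cite{BFLL}. At no extra cost, it
confirms this prediction, which to our knowledge was open.

\begin{theorem}\label{T2}
As $\min\{p,q\}\to\infty$, with torus links allowed,
\[ \frac{2}{pq}\,g_4(T(p,q))\longrightarrow\frac12. \]
\end{theorem}

We derive both theorems from the fact that $2j+3$ twists unknot $T(3,3j+4)$.
In~\cite{BBL}, this is shown in five separate cases, by a calculus for positive
$3$-braids. Here it comes from a single conjugacy in the braid group
(Example~\ref{three}). A well-known deformation of plane curves passes the
resulting defect on to thicker torus knots. This gives Theorem~\ref{T1} except
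on four strands, where only $T(4,7)$ needs a calculation of its own. For
Theorem~\ref{T2}, we take iterated $3$-cables. McCoy's induction doubles the
number of strands, and~\cite{BBL} runs the same induction starting from three
strands. Tripling instead lets us use the three-strand estimate at every step.

The tools in Section~\ref{sec2} are due to others and are credited there. We
include their proofs, so that the upper bounds rest only on Freedman's theorem
and on textbook facts about surfaces, braids and Milnor fibres.
Theorems~\ref{T2} and~\ref{T1} are proved, independently of each other, in
Sections~\ref{sec3} and~\ref{sec4}.

\section{Construction of slice surfaces}\label{sec2}

Seifert surfaces and slice surfaces of links are connected and oriented, and
the parameters of torus links are positive. The standard generators of the
braid group $B_n$ are $a_1,\dots,a_{n-1}$, and we abbreviate $a_1,a_2,a_3$ to
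$a,b,c$. The full twist $F_n=(a_1\cdots a_{n-1})^n$ is central in $B_n$.
Conjugacy is denoted by~$\sim$.

A \emph{twist} on a knot $K$ is a $\pm1$-surgery along an unknotted circle $C$
with $\lk(C,K)=0$. It inserts a full twist into the strands passing
through~$C$. Crossing changes are examples. The \emph{untwisting number} $t(K)$
is the least number of twists that turn $K$ into the unknot~\cite{In}. Recall
that a twist changes the linking number of disjoint cycles $x,y$ in the
complement of $C$ by
\begin{equation}\label{lk}
\pm\lk(x,C)\lk(y,C).
\end{equation}

\begin{prop}[McCoy~\cite{Mc}]\label{tool}
Every knot satisfies $g_4(K)\le t(K)$.
\end{prop}

We postpone the proof and first untwist some knots. The first of the following
moves is from~\cite{Mc}, the second from~\cite{BBL}.

\begin{lemma}\label{moves}
Consider braids whose closures are knots.
\begin{enumerate}
\item[(i)] For $\beta\in B_4$, one twist turns the closure of $F_4\beta$ into
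that of $a^4c^4\beta$.
\item[(ii)] For $\beta\in B_3$, two twists turn the closure of $F_3^2\beta$
into that of $a^6\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A positive crossing is made negative by a right-handed twist along a circle
through which its two strands pass in opposite directions. Doubling both
strands turns the crossing into $X=bacb$. The same twist now changes all four
crossings of $X$ and adds a right-handed full twist to each pair of strands.
Thus it replaces $X$ by $X^{-1}a^2c^2$, and $F_4=X^2a^2c^2$ by $a^4c^4$.

(ii) We have $F_3=ba^2ba^2$ and $F_4=F_3\,cba^2bc$. By a Markov move,
$F_3^2\beta$ has the same closure as the $4$-braid
\[ F_3\,c\,F_3\,\beta=F_4\,c^{-1}a^2\beta. \]
Move (i) turns this into $a^6c^3\beta$, and a crossing change into $a^6c\beta$.
Another Markov move removes $c$.
\end{proof}

\begin{example}\label{three}
For $j\ge0$, let $K_j$ be the closure of the $3$-braid $F_3^ja^5b$. The key
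observation is the conjugacy
\[ F_3\,a^{-1}b=ba^2bab=ba^3ba\sim a^3bab=a^4ba\sim a^5b. \]
It shows that $K_j$ is also the closure of $F_3^{j+1}a^{-1}b$. For $j\ge1$,
move~(ii) turns this braid into $F_3^{j-1}a^5b$. So two twists lead from $K_j$
to $K_{j-1}$. As $K_0=T(2,5)$ is unknotted by two crossing changes, we obtain
$t(K_j)\le 2j+2$. The knot $T(3,3j+4)$ is the closure of $F_3^{j+1}ab$, which
is one crossing change away from $K_j$. Its genus is $3j+3$, so
\begin{equation}\label{eq3}
t(T(3,3j+4))\le 2j+3
\qquad\text{and}\qquad
\Delta g(T(3,3j+4))\ge j.
\end{equation}
\end{example}

\begin{example}\label{t47}
We claim that $t(T(4,7))\le7$. (The four-strand bound of~\cite{BBL} gives $8$,
which is too weak for Theorem~\ref{T1}.) The half twist $H=(acb)^2=abcaba$
satisfies $H^2=F_4$, $Hc=aH$ and $cH=Ha$. Since $acb\sim abc$, the knot
$T(4,7)$ is the closure of $(acb)^7=F_4Hacb$. Move~(i) turns this into
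\[ a^4c^4Hacb=a^5Ha^5b. \]
The letter $c$ occurs only once here, and a Markov move removes it. Using
$ababa=F_3b^{-1}$ and $b^{-1}ab=aba^{-1}$, we are left with the $3$-braid
\[ F_3\,a^5b^{-1}a^5b=F_3\,a^6b^5a^{-1}\sim F_3\,a^5b^5. \]
Two crossing changes lead to $K_1$. Hence $t(T(4,7))\le1+2+4=7$.
\end{example}

The following proof is a variant of McCoy's stabilisation argument. Its last
step is Rudolph's method~\cite{Ru}, in the homological form used
in~\cite{Fe2,BFLL}. It relies on Freedman's theorem that a knot with Alexander
polynomial $1$ bounds a locally flat disc in the $4$-ball
\cite[Theorem~11.7B]{FQ}.

\begin{proof}[Proof of Proposition~\ref{tool}]
Let $K$ arise from the unknot by $n$ twists. By general position, we may view
the twisting circles as disjoint curves in the complement of the unknot.
By~\eqref{lk}, each has linking number zero with it. After adding tubes, a
Seifert surface of the unknot therefore misses all of them. The twists carry
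this surface to a Seifert surface $\Sigma$ of $K$, of genus $h$, say. Let
$\theta(x,y)=\lk(x^+,y)$ be the Seifert form of $\Sigma$, and let $\theta_0$ be
the Seifert form before twisting. By~\eqref{lk},
\[ \theta(x,y)=\theta_0(x,y)+\sum_{i=1}^n\varepsilon_i\,\ell_i(x)\ell_i(y) \]
for some signs $\varepsilon_i$ and homomorphisms
$\ell_i\colon H_1(\Sigma)\to\mathbb Z$.

By Alexander duality, the $\ell_i$ are the linking numbers with $n$ disjoint
knots in the complement of $\Sigma$. Surround these knots by thin tori, and
join the outer side of each torus to the positive side of $\Sigma$ by a tube.
The result is a Seifert surface $\widetilde\Sigma$ of $K$ of genus $h+n$, whose
Seifert form we still call $\theta$. The meridians $\mu_i$ and longitudes
$\lambda_i$ of the tori, suitably oriented, satisfy
\[
\theta(\lambda_i,y)=\ell_i(y),\quad \theta(\mu_i,y)=0,\quad
\theta(\mu_i,\lambda_j)=\delta_{ij},\quad \theta(\,\cdot\,,\mu_i)=0
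\]
for $y\in H_1(\Sigma)$. For $x\in H_1(\Sigma)$, put
$x'=x+\sum_i\ell_i(x)\lambda_i$ and
$\varphi_i(x)=\theta(x',\lambda_i)+(1+\varepsilon_i)\ell_i(x)$. Then
\[ \theta(x',y')=\theta_0(x,y)+\sum_i\varphi_i(x)\ell_i(y). \]
Since $\theta(\mu_i,y')=\ell_i(y)$, the classes
$x''=x'-\sum_i\varphi_i(x)\mu_i$ satisfy
\[ \theta(x'',y'')=\theta_0(x,y). \]

In particular, the linear map $x\mapsto x''$ preserves intersection numbers. So
it sends a symplectic basis of $H_1(\Sigma)$ to part of a symplectic basis of
$H_1(\widetilde\Sigma)$. The diffeomorphisms of $\widetilde\Sigma$ act
transitively on symplectic bases \cite[Chapter~6]{FM}. Hence the image of our
map is the first homology of a subsurface of genus $h$ with one boundary curve.
This subsurface has Seifert form $\theta_0$, so its boundary has Alexander
polynomial~$1$. Replacing it by Freedman's disc gives a slice surface of genus
$n$ for $K$.
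\end{proof}

Finally, we transfer genus defect between torus links. In~\cite{BFLL}, this is
done with Baader's scissor equivalence~\cite{Ba1}. We use the corresponding
deformation of singularities, which appears in \cite[Section~4]{Ba2}; see also
\cite[Section~6]{Fe1}.

\begin{lemma}\label{inherit}
The defect $\Delta g(T(p,q))$ is non-decreasing in each parameter. Moreover, if
$n<p$ and $1\le N\le p\lfloor q/n\rfloor$, then
\[ \Delta g(T(p,q))\ge\Delta g(T(n,N)). \]
\end{lemma}

\begin{proof}
Let $f_s(x,y)$ be a polynomial family of isolated plane curve singularities at
the origin, with link $L$ for $s=0$ and link $L'$ for small $s\ne0$. Choose in
turn a Milnor ball $B$ for $f_0$, a small $s\ne0$, a Milnor ball $B'\subset B$
for $f_s$, and a small $\eta\neq0$. The curve $f_s=\eta$ meets $B$ and $B'$ in
copies of the Milnor fibres of $f_0$ and $f_s$. These are connected and have
genus $g(L)$ and $g(L')$, being diffeomorphic to the fibre surfaces of the two
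links~\cite{Mi}. Replacing the part in $B'$ by a slice surface of minimal genus
for $L'$ shows that $\Delta g(L)\ge\Delta g(L')$.

For $q'<q$, the family $y^p+x^q+sx^{q'}$ has $L=T(p,q)$ and $L'=T(p,q')$. This
proves the first statement. For the second, put $r=\lfloor q/n\rfloor$ and
\[ f_s=y^p+(x^r+sy)^n, \]
so that $L=T(p,nr)$. For $s\ne0$, in the coordinates $x$ and $z=x^r+sy$, we
have $f_s=z^n+s^{-p}(z-x^r)^p$. Give $z$ and $x$ the weights $\frac1n$ and
$\frac1{pr}$. The monomials $z^n$ and $x^{pr}$ have weight one. As $n<p$, all
the other monomials have higher weight, and so do not affect the link. Thus
$L'=T(n,pr)$. Since $q\ge nr$ and $pr\ge N$, the first statement finishes the
proof.
\end{proof}

\section{Genus defect of large torus knots}\label{sec3}

Let $J_{3,N}$ be the $(3,N)$-cable of a knot $J$, where $3\nmid N$.
By~\eqref{lk}, a twist on $J$ preserves the zero framing. It is therefore also
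a twist on $J_{3,N}$, and it produces the $(3,N)$-cable of the twisted knot.
Untwisting $J$ in this way, we find
\begin{equation}\label{cable}
t(J_{3,N})\le t(J)+t(T(3,N)).
\end{equation}
This observation is taken from~\cite{Mc}; compare~\cite{In,FMP}. It is applied
to cables of torus knots in~\cite{BLMT}.

\begin{prop}\label{powers}
If $n$ is a power of three, there is a constant $C_n$ such that for all
$m\ge0$,
\[ t(T(n,nm+1))\le\frac{n^2-1}{4}\,m+C_n. \]
\end{prop}

\begin{proof}
The case $n=1$ is trivial. We pass from $n$ to $3n$. The knot $J=T(n,nm+1)$ is
the closure of $F_n^m\,a_1\cdots a_{n-1}$, a diagram of writhe $(n-1)(nm+1)$.
Let $\gamma\in B_{3n}$ be obtained by tripling each strand of
$a_1\cdots a_{n-1}$ and appending $a_1a_2$. The braid $F_{3n}$ is obtained by
tripling each strand of $F_n$ and adding a full twist to each of the $n$
triples. Hence the closure of $F_{3n}^m\gamma$ is the cable $J_{3,3f+1}$, where
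\[ f=(n-1)(nm+1)+nm=n^2m+n-1. \]
By~\eqref{cable} and~\eqref{eq3}, its untwisting number is at most $t(J)+2f+1$.

The permutation of $\gamma$ is a $3n$-cycle. So a conjugate of $\gamma$ has the
same permutation as $a_1\cdots a_{3n-1}$, and differs from that braid by
finitely many crossing changes. Since $F_{3n}$ is central, the same crossing
changes turn $J_{3,3f+1}$ into $T(3n,3nm+1)$, for every $m$. Up to a constant
independent of $m$, the untwisting number of this torus knot is thus at most
\[ \frac{n^2-1}{4}\,m+2n^2m=\frac{(3n)^2-1}{4}\,m. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Fix a power $n$ of three. The genus of $T(n,nm+1)$ is $\frac12n(n-1)m$, so
Propositions~\ref{tool} and~\ref{powers} give
\[ \Delta g(T(n,nm+1))\ge\frac{(n-1)^2}{4}\,m-C_n. \]
For $p,q>n$, let $m$ be the largest integer with
$nm+1\le p\lfloor q/n\rfloor$. By Lemma~\ref{inherit}, the same lower bound
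holds for $\Delta g(T(p,q))$. We have $g(T(p,q))\le\frac{pq}{2}$, and
$\frac{m}{pq}\to\frac1{n^2}$ as $\min\{p,q\}\to\infty$. Therefore
\[
\limsup\frac{2}{pq}\,g_4(T(p,q))\le1-\frac12\Bigl(1-\frac1n\Bigr)^2.
\]
For $n=9$, the right-hand side is already $\frac{49}{81}<\frac34$. As
$n\to\infty$, it tends to~$\frac12$.

The matching lower bound is the classical one noted in~\cite{BFLL}. A link $L$
with $d$ components satisfies $|\sigma(L)|\le2g_4(L)+d-1$ \cite{KT,Po}. For
$L=T(p,q)$, we have $d\le\min\{p,q\}$ and
$\frac{1}{pq}|\sigma(L)|\to\frac12$ \cite{GLM}.
\end{proof}

\section{Genus defect of small torus knots}\label{sec4}

The estimates of Section~\ref{sec2} are precise enough to cover all parameters,
including the smallest ones.

\begin{proof}[Proof of Theorem~\ref{T1}]
We have to show that $\Delta g\ge g/7$ for $K=T(p,q)$. This is clear for the
unknot, so let $\min\{p,q\}\ge3$.

\smallskip
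\emph{Three strands.} Here $K$ is $T(3,3j+4)$ or $T(3,3j+5)$, with $j\ge1$. We
have $\Delta g\ge j$ by~\eqref{eq3} and Lemma~\ref{inherit}, whereas
$g\le3j+4\le7j$.

\smallskip
\emph{Four strands.} Move~(i) and four crossing changes remove a full twist
$F_4$. So five twists lead from $T(4,q+4)$ to $T(4,q)$, while the genus drops
by six. The inequality $t\le\frac56g$ holds for the unknot $T(4,1)$. It also
holds for $T(4,7)$, which has genus $9$, by Example~\ref{t47}. Hence it holds
for $T(4,q)$ for every odd $q\ge5$, and Proposition~\ref{tool} applies.

\smallskip
\emph{Five or more strands.} Order the parameters so that $p\ge5$ is odd and
$q\ge6$, and put $r=\lfloor q/3\rfloor\ge2$. By~\eqref{eq3} and
Lemma~\ref{inherit} with $n=3$,
\[
\Delta g\ge\Bigl\lfloor\frac{pr-4}{3}\Bigr\rfloor,
\qquad\text{whereas}\qquad
\frac g7\le\frac{(p-1)(3r+1)}{14}.
\]
If $r=2$, the last expression is the integer $\frac{p-1}2$, which is at most
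$\frac{2p-4}3$ because $p\ge5$. If $r\ge3$, then
\[
\Delta g-\frac g7\ge\frac{pr-6}{3}-\frac{(p-1)(3r+1)}{14}
=\frac{p(5r-3)+9r-81}{42},
\]
and the numerator is at least $60+27-81>0$.
\end{proof}

\begin{remark}
In~\cite{BFLL}, Theorem~\ref{T1} is extended to torus links, with the further
exceptions $T(3,3)$, $T(3,6)$ and $T(4,4)$. This also follows from the above,
by the monotonicity of the defect. For $j\ge1$, the links $T(3,3j+6)$ and
$T(4,4j+2)$ have defect at least $j$, and genus $3j+4$ and $6j+1$. The link
$T(4,4j+4)$ has the same genus as $T(4,4j+3)$. On five or more strands, the
parity of $p$ was used only for $r=2$. This leaves $T(5,5)$, $T(6,6)$, $T(6,8)$
and $T(8,8)$, of genus $6$, $10$, $17$ and $21$. They inherit defects $1$, $2$,
$3$ and $3$ from $T(4,5)$, $T(5,6)$, $T(6,7)$ and $T(6,7)$, respectively.
\end{remark}

\end{document}
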